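\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\usepackage[bookmarksnumbered]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\de}{\mathrm d}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\Fr}{\mathcal O}
\newcommand{\vv}{\mathrm v}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\On}{\mathrm O(n)}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Hopf rigidity without periodicity]{The mean Morse index of stationary spacetimes and Hopf rigidity without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

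\begin{document}

\begin{abstract}
Given a stationary spacetime of bounded geometry, whose $n$-di\-men\-sion\-al space is uniformly simply connected and has volume growth of degree less than $n+1$, we consider the average Morse index per unit length of its geodesics. We prove that this number vanishes for light rays only if the spacetime is conformally flat in the mean, and that it vanishes for timelike, or for spacelike, geodesics only if the spacetime is flat in the mean. No periodicity and no decay at infinity are assumed. As a special case, the curvature of a simply connected Riemannian manifold with bounded geometry, no conjugate points and growth of degree less than $n+1$ has mean zero. This extends the theorem of Hopf and Burago--Ivanov from periodic metrics to manifolds with no symmetry, and shows that almost periodic and ergodic random metrics on $\R^n$ without conjugate points are flat.
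\end{abstract}

\maketitle

\section{Introduction}

In a stationary Lorentzian manifold every geodesic segment, whatever its causal character, has a finite Morse index. The index is taken on the variations that respect the conservation law of the timelike Killing field. Giannoni, Masiello, Piccione and Tausk \cite{GMPT} identified it with the Maslov index. Javaloyes, Masiello and Piccione \cite{JMP} showed that, up to one unit, it counts a discrete set of \emph{pseudo conjugate} instants, and they observed how little is known about the distribution of conjugate points in stationary manifolds. That problem has a local side, namely the possible accumulation of conjugate instants along one geodesic (cf.\ \cite{PT}), which we do not consider. We study its global side: when must conjugate points occur, and when do they occur with positive frequency?

The Riemannian model for an answer is the theorem of Hopf \cite{Hopf} and Burago--Ivanov \cite{BI}: a periodic metric on $\R^n$ without conjugate points is flat. Lebedeva \cite{Leb} extended it to compact spaces whose fundamental group has polynomial growth. Without a cocompact group of isometries, rigidity is known for surfaces under conditions at infinity \cite{BK,BE}, and in all dimensions for metrics that are Euclidean outside a compact set \cite{Cr} or asymptotically Euclidean \cite{GMT}. In Lorentzian geometry, Palomo and Romero \cite{PR} proved the flatness of conformally stationary two-tori without conjugate points, and integral obstructions for compact manifolds are given in \cite{GPR}. There are nonflat Lorentzian two-tori without conjugate points \cite{BM,Me}. Light rays in stationary spacetimes are magnetic geodesics, and for these Bialy \cite{Bi} proved rigidity on conformally flat tori; see also \cite{AMT}. In spatial dimension at least three, these results do not cover geometries whose curvature neither repeats periodically nor dies out. To our knowledge, even the case of quasi-periodic Riemannian metrics has not been treated.

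\smallskip

The purpose of this paper is to prove a rigidity theorem in which periodicity is replaced by a bound on volume growth. Consider a standard stationary spacetime, written as
\begin{equation}\label{eq:metric}
M=\R\times S,\qquad g=\beta\,\big[h-(\de t-\alpha)^2\big],\qquad \Y=\partial_t ,
\end{equation}
where $h$ is a Riemannian metric, $\alpha$ a one-form and $\beta$ a positive function on the $n$-dimensional manifold $S$, $n\ge2$. We assume that these data have bounded geometry, that $S$ is uniformly simply connected, and that
\[
\vol\, B(x,r)\le Cr^Q\quad\text{for all $x\in S$, $r\ge1$},\qquad\text{with } Q<n+1 .
\]
All this holds, with $Q=n$, for any standard stationary metric on $\R\times\R^n$ whose coefficients are uniformly nondegenerate and bounded with all their derivatives. Means of functions on $S$ are taken along an arbitrary F\o lner sequence, for instance along balls with suitable radii. We group the geodesics by the value of the conserved quantity $\kappa=g(\dot\gamma,\dot\gamma)/g(\dot\gamma,\Y)^2$, and we let $\bar\mu_\kappa$ be their mean Morse index per unit length. Light rays correspond to $\kappa=0$.

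Our main result, Theorem~\ref{thm:main}, holds for $\kappa$ in an open half-line containing $[0,\infty[$. It says that
\[
\bar\mu_\kappa=0\quad\Longleftrightarrow\quad
\text{$|R^{(1+\kappa\beta)h}|+|\de\alpha|$ has mean zero,}
\]
where $R$ denotes the curvature tensor. If this happens for two values of $\kappa$, then the curvature of $g$ has mean zero. Thus curvature of positive density forces conjugate points of positive density. For spacetimes without conjugate points it suffices that $S$ be simply connected (Corollary~\ref{cor:noconj}). For almost periodic or ergodic random coefficients we obtain exact rigidity: light rays have a positive density of conjugate points unless the spacetime is conformal to Minkowski space (Corollary~\ref{cor:random}).

The Riemannian case (Corollary~\ref{cor:riem}) already goes beyond \cite{BI}. A complete simply connected $n$-manifold with bounded geometry, no conjugate points and growth of degree less than $n+1$ has curvature of mean zero, and so it contains arbitrarily large balls that are arbitrarily close to flat. Examples in Section~\ref{sec:distribution} show that one cannot conclude flatness, and that some restriction on the growth is needed. We do not know whether the exponent $n+1$ is optimal.

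\smallskip

The proof starts from an inequality of Burago and Ivanov: the time average, along the geodesic flow, of a one-form of norm at most one has mean square at most $1/n$. On a torus they apply it to Busemann functions, and they use that these depend on an $n$-dimensional space of cohomology classes. In our setting there are no cohomology classes, and the main work is to replace them. We pass to a random limit manifold in the manner of \cite{BS,AB}. Polynomial growth allows us to equip it with countably many functions that together calibrate almost every geodesic (Proposition~\ref{prop:calib}); they are distances from colored nets, a device that goes back to Assouad \cite{As}. We then use random walks with a drift to show that the time averages of their differentials span a space of dimension at most $Q$ (Lemma~\ref{lem:dim}). This is a large scale analogue of the dimension bounds in the differentiation theory of metric measure spaces \cite{Ch,Sc}. Since a dimension is an integer, it is at most $n$. A covariance argument, which takes the place of the John ellipsoid of \cite{BI}, then gives $n$ parallel one-forms. These steps occupy Sections~\ref{sec:abstract} and~\ref{sec:randers}. In Section~\ref{sec:stationary} we compare the Lorentzian index with that of a Randers metric and deduce the main theorem.

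\section{An abstract rigidity theorem}\label{sec:abstract}

In this section we prove that a random Randers manifold of slow growth, almost all of whose geodesics are calibrated, is flat (Proposition~\ref{prop:abstract}). Our reference for Finsler geometry is \cite{BCS}.

\subsection{Randers metrics of bounded geometry}

\begin{definition}\label{def:triple}
A \emph{bounded triple} $(S,h,\alpha)$ consists of a complete connected Riemannian $n$-manifold with positive injectivity radius, $n\ge2$, and a one-form $\alpha$, such that the curvature tensor $R^h$ and $\alpha$ are bounded together with each of their covariant derivatives, and
$\lambda:=1-\sup|\alpha|>0$.
\end{definition}

We write $\dist$ and $B(x,r)$ for the distance and the open balls of $h$, and we set
\[
\vv(x,r)=\vol\,B(x,r),\qquad \K=|R^h|+|\de\alpha| .
\]
Note that $\inf_x\vv(x,1)>0$. Two further conditions will be used.
\begin{itemize}
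\item[(G)] There are $C>0$ and $Q\in[1,n+1[$ such that $\vv(x,r)\le Cr^Q$ for all $x\in S$ and $r\ge1$.
\item[(U)] For each $r>0$ there is $r'\ge r$ such that, for all $x$, every loop in $B(x,r)$ is contractible in $B(x,r')$.
\end{itemize}
Condition (U) is what we call uniform simple connectivity. It is not needed in this section.

The \emph{Randers metric} of the triple is $F(v)=|v|+\alpha(v)$. Its nonsymmetric distance satisfies $\lambda\,\dist\le d_F\le2\,\dist$, and any two points are joined by a minimizing $F$-geodesic. We always parameterize $F$-geodesics with unit $h$-speed. They are then the solutions of $\nabla_{\dot x}\dot x=\B\dot x$, where $\B$ is the skew-symmetric endomorphism defined by $h(\B v,w)=\de\alpha(w,v)$.

Let $\Fr(S)$ be the bundle of orthonormal frames $e=(e_1,\dots,e_n)$, with the measure given by the Riemannian volume on the base and the Haar probability on the fibers. The equations
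\[
\dot x=e_1,\qquad \nabla_{\dot x}e_a=\B e_a\quad(a=1,\dots,n)
\]
define a flow $\phi_t$ on $\Fr(S)$, whose orbits project to the $F$-geodesics. Its generator is the sum of the generator of the Riemannian frame flow and a vertical field that is an infinitesimal isometry of each fiber. Hence $\phi_t$ preserves the measure, and so does the action of $\On$ on frames.

\subsection{The space of framed manifolds}\label{sub:space}

Fix a bounded triple satisfying (G), a countable (possibly empty) set $\I$, and positive constants $C_{i,m}$ for $i\in\I$, $m\ge2$. A \emph{marking} of $S$ is a family $(u_i)_{i\in\I}$ of smooth functions, each given up to an additive constant, with
\begin{equation}\label{eq:marking}
|\de u_i-\alpha|\le1,\qquad |\nabla^mu_i|\le C_{i,m}.
\end{equation}
Let $\Omega$ be the set of isomorphism classes of objects
\[
\omega=\big(N,h,\alpha,(u_i),e\big),\qquad e\in\Fr(N),
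\]
that are pointed smooth limits of copies of $(S,h,\alpha)$ with arbitrary markings and frames. It is a compact metrizable space (Lemma~\ref{lem:compact}). Every such $N$ satisfies the same bounds as $S$, including (G). If $S$ satisfies (U), then $N$ is simply connected, because a loop in $N$ can be copied into $S$ and contracted there within a ball of controlled radius.

The base point of $e$ is denoted by $x$, and quantities such as $\K$ or $\vv(x,r)$, evaluated at $x$, are regarded as functions on $\Omega$. Replacing $e$ by any other frame of $N$ gives another point of $\Omega$. In particular, $\phi_t$ and $\On$ act continuously on $\Omega$. A Borel probability $P$ on $\Omega$ is \emph{invariant} if both actions preserve it. It is \emph{ergodic} if, in addition, the only elements of $L^2(P)$ fixed by both actions are the constants. Norms $\|\cdot\|$ are those of $L^2(P)$.

\begin{lemma}\label{lem:local}
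Let $P$ be invariant.
\begin{itemize}
\item[(a)] If $\omega$ is in the support of $P$, then so is every point obtained from $\omega$ by changing the frame to another frame of $N$.
\item[(b)] Let $B_\omega=B(x,\lambda/2)\subset N$. There is a constant $C'$ such that, for every continuous $\Phi\ge0$ on $\Omega$,
\[
\int_\Omega\Big(\int_{\Fr(B_\omega)}\Phi\Big)\,\de P(\omega)\le C'\int_\Omega\Phi\,\de P .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The support is preserved by both actions, and any two points of $N$ are joined by an $F$-geodesic. This gives (a).

In (b) we may assume that $\Phi$ is $\On$-invariant. Every point of $B_\omega$ is reached from $x$ by an $F$-geodesic in time at most $1$. The map that sends a unit vector at $x$ and a time $s\in[0,1]$ to the corresponding point has uniformly bounded Jacobian. By the area formula, the inner integral is at most
$C'\int_{\On}\int_0^1\Phi\big(\phi_s(\varrho\,\omega)\big)\,\de s\,\de\varrho$.
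Now integrate in $\omega$ and use invariance.
\end{proof}

For an invariant $P$, let $\Pi$ be the orthogonal projection of $L^2(P)$ onto the functions invariant under the flow $\phi_t$. Define
\[
\eta_i(\omega)=(\de u_i-\alpha)(e_1),\qquad
f_i(\omega)=\limsup_{T\to\infty}\frac1T\int_0^T\eta_i(\phi_t\omega)\,\de t .
\]
By Birkhoff's theorem, $f_i=\Pi\eta_i$ almost everywhere, for every invariant $P$. Averaging over $\On$ and using \eqref{eq:marking}, we get
\begin{equation}\label{eq:BI}
\int f_i\,\de P=\int\eta_i\,\de P=0,\qquad \|f_i\|^2\le\|\eta_i\|^2\le\frac1n .
\end{equation}
This is the inequality of \cite{BI}. We have $f_i\le1$, and equality at $\omega$ means that $u_i$ grows along the geodesic of $\omega$, on average, as fast as the $F$-length.

\subsection{The dimension of the space of time averages}

\begin{lemma}\label{lem:dim}
If $P$ is ergodic, then the functions $\Pi\big(\de u_i(e_1)\big)$, $i\in\I$, span a subspace of $L^2(P)$ of dimension at most $n$.
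\end{lemma}

\begin{proof}
Suppose not. Then there is a map $U=(u_{i_1},\dots,u_{i_{n+1}})$ such that the components of $D=\Pi\big(\de U(e_1)\big)$ are linearly independent. We will use $U$ to find too many disjoint balls.

\emph{Step 1: random walks with a drift.} Let $A\subset\Omega$ be a Borel set invariant under $\phi_t$. Let $\sigma_s$ be the flow equal to $\phi_{2s}$ on $A$ and to $\phi_s$ outside $A$. It preserves $P$. A \emph{step of type $A$} is the random map $\omega\mapsto\sigma_s(\varrho\,\omega)$, with $(\varrho,s)$ uniformly distributed in $\On\times[0,1]$. We view it as a motion of the frame inside $N$. It preserves $P$ and moves the base point by at most $2$. Since $\de U(e_1)$ has integral zero, the expected increment of $U$ in one step is
\[
z(A)=\frac12\int_\Omega(1+\mathbf 1_A)\,\de U(e_1)\,\de P=\frac12\int_AD\,\de P .
\]
Suppose that an element of $L^2(P)$ is fixed by almost all the maps $\sigma_s\circ\varrho$. By strong continuity it is fixed by all of them. It is therefore fixed by $\On$ and by $\phi_t$, and so it is constant. By Kakutani's random ergodic theorem \cite{Ka}, the process of independent steps, started with law $P$, is ergodic. Hence the increment of $U$ after $L$ steps is $Lz(A)+o(L)$ in $L^1$.

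The vectors $z(A)$ span $\R^{n+1}$. Indeed, if $c$ is orthogonal to all of them, then taking $A=\{\pm\langle c,D\rangle>0\}$ gives $\langle c,D\rangle=0$, so $c=0$. Fix $A_1,\dots,A_{n+1}$ such that the vectors $z_a=z(A_a)$ form a basis.

\emph{Step 2: separated points.} Fix an integer $m\ge2$, and let $L$ be a large integer. Choose $\omega$ with law $P$. For each $p\in\{1,\dots,m\}^{n+1}$, start from $\omega$ and perform $p_1L$ steps of type $A_1$, then $p_2L$ steps of type $A_2$, and so on. Let $y_p\in N$ be the final base point. All intermediate and final states have law $P$. Thus $\dist(x,y_p)\le2(n+1)mL$, and by Step 1
\[
U(y_p)-U(x)=L\sum_ap_az_a+o(L)\qquad\text{in }L^1 .
\]
The map $U$ has a uniform Lipschitz constant. So there is $c\in\,]0,1]$, independent of $m$ and $L$, such that the $m^{n+1}$ balls $B(y_p,cL)$ are pairwise disjoint with probability tending to one as $L\to\infty$. They are always contained in $B\big(x,(2n+3)mL\big)$.

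\emph{Step 3: growth.} Consider the random variable
\[
\log\vv\big(x,(2n+3)mL\big)-\frac1{m^{n+1}}\sum_p\log\vv(y_p,cL).
\]
It is nonnegative. When the balls are disjoint it is at least $(n+1)\log m$, by concavity of the logarithm. Put $\Gamma(r)=\int\log\vv(x,r)\,\de P$, a nondecreasing function that is finite for $r\ge1$. Taking expectations, we obtain
\[
\liminf_{L\to\infty}\Big[\Gamma\big((2n+3)mL\big)-\Gamma(cL)\Big]\ge(n+1)\log m .
\]
Choose $Q'\in\,]Q,n+1[$. Then choose $m$ so large that $\Lambda=2(2n+3)m/c$ satisfies $Q'\log\Lambda<(n+1)\log m$. Taking $L=\lceil r/c\rceil$, we find
$\Gamma(\Lambda r)\ge\Gamma(r)+Q'\log\Lambda$ for all large $r$. Iterating this inequality contradicts the bound $\Gamma(r)\le Q\log r+\log C$ given by (G).
\end{proof}

\subsection{Calibrated measures}

The next lemma concerns an arbitrary probability space.

\begin{lemma}\label{lem:cov}
Let $(f_i)$ be a countable family in $L^2(P)$ with
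\[
\int f_i\,\de P=0,\qquad\|f_i\|^2\le\frac1n,\qquad \sup_if_i=1\quad\text{a.e.}
\]
Assume that the span $W$ of the differences $f_i-f_j$ has dimension at most $n$. Let $W_1$ be the set of elements of squared norm $1/n$ in the closure of $\{f_i\}$. Then:
\begin{itemize}
\item[(a)] $W$ has an orthonormal basis $w_1,\dots,w_n$, and $\sum_aw_a^2=n$ a.e.;
\item[(b)] $W$ is spanned by differences of elements of $W_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $b=\dim W$, and let $w=(w_1,\dots,w_b)$ be an orthonormal basis. Write $f_i=f_*+\langle c_i,w\rangle$ with $c_i\in\R^b$ and $f_*\perp W$; the function $f_*$ does not depend on $i$. Both $w$ and $f_*$ have integral zero. Moreover $|c_i|\le r$, where $r^2=1/n-\|f_*\|^2$. Hence $1\le f_*+r|w|$ a.e., and integration gives
\[
1\le r\int|w|\,\de P\le r\Big(\int|w|^2\,\de P\Big)^{1/2}=r\sqrt b\le1 .
\]
Equality holds throughout. So $b=n$, $f_*=0$ and $|w|=\sqrt n$ a.e., which proves (a).

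For almost every $\omega$ there is $c$ in the closure of $\{c_i\}$ with $\langle c,w(\omega)\rangle=1$. Since $|c|\le1/\sqrt n$, necessarily $c=w(\omega)/n$, and so $\langle c,w\rangle\in W_1$. The vectors $w(\omega)/n$ obtained in this way lie in no affine hyperplane, because $w$ has integral zero and orthonormal components. This proves (b).
\end{proof}

\begin{proposition}[Abstract rigidity theorem]\label{prop:abstract}
Let $P$ be an invariant probability on $\Omega$ such that $\sup_if_i=1$ almost everywhere. Then $\int\K\,\de P=0$.
\end{proposition}

\begin{proof}
The invariant probabilities form a compact convex metrizable set, whose extreme points are ergodic. By Choquet's theorem, $P$ is an average of ergodic measures. Almost all of them give full measure to the Borel set $\{\sup_if_i=1\}$. So we may assume that $P$ is ergodic.

Since $f_i-f_j=\Pi\big((\de u_i-\de u_j)(e_1)\big)$, Lemma~\ref{lem:dim} and \eqref{eq:BI} allow us to apply Lemma~\ref{lem:cov}. Suppose that $f_{i_m}\to f\in W_1$. Then
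\[
\|\eta_{i_m}-f_{i_m}\|^2=\|\eta_{i_m}\|^2-\|f_{i_m}\|^2\le\frac1n-\|f_{i_m}\|^2\longrightarrow0 ,
\]
so $\eta_{i_m}\to f$ as well. The form $\alpha$ cancels in the differences $\eta_i-\eta_j$. By Lemma~\ref{lem:cov}(b), there are therefore $\R^n$-valued maps $U^m$, whose components are finite linear combinations of the $u_i$, such that $\theta^m=\de U^m(e_1)$ satisfies $\|\theta^m-w\|\le2^{-m}$.

The function $w$ is invariant under the flow, and $|w|=\sqrt n$. Hence the continuous functions
\[
\Phi_m=|\theta^{m+1}-\theta^m|+\int_0^1|\theta^m\circ\phi_t-\theta^m|\,\de t+\big||\theta^m|-\sqrt n\big|
\]
have integral $O(2^{-m})$. By Lemma~\ref{lem:local}(b), for almost every $\omega$ we have $\sum_m\int_{\Fr(B_\omega)}\Phi_m<\infty$. Fix such an $\omega$.

The first term of $\Phi_m$ shows that the components of $\de U^m$ converge in $L^1(B_\omega)$ to one-forms $\zeta_1,\dots,\zeta_n$, which are closed as distributions. The third term gives $\sum_a\zeta_a(v)^2=n$ for almost all unit vectors $v$ over $B_\omega$. So the $\zeta_a$ are bounded and span the cotangent space almost everywhere. The second term shows that each function $v\mapsto\zeta_a(v)$ is invariant under the local flow on the unit tangent bundle of $B_\omega$. In the sense of distributions, this reads
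\[
(\nabla_v\zeta_a)(v)+\zeta_a(\B v)=0 .
\]
The first summand is even in $v$ and the second is odd, so both vanish. Thus $\nabla\zeta_a$ is skew-symmetric. It is also symmetric, because $\zeta_a$ is closed. Therefore each $\zeta_a$ is parallel, and in particular smooth. A parallel coframe exists on $B_\omega$, so $h$ is flat there. Finally, $\zeta_a\circ\B=0$ for all $a$ gives $\de\alpha=0$ on $B_\omega$. Hence $\K(\omega)=0$.
\end{proof}

\section{Conjugate points and the mean curvature tensor of a Randers metric}\label{sec:randers}

Throughout this section, $(S,h,\alpha)$ is a bounded triple satisfying (G).

\subsection{F\o lner averages}\label{sub:folner}

For $E\subset S$, let $\partial_rE$ be the set of points at distance at most $r$ from both $E$ and its complement. A sequence $(E_k)$ of Borel sets of finite positive volume is a \emph{F\o lner sequence} if
\[
\tau_k(r):=\vol(\partial_rE_k)/\vol(E_k)\longrightarrow0\qquad\text{for every }r>0 .
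\]
Such sequences exist. Indeed, by (G), for fixed $p\in S$ and $r>0$ the sum of $\log\big(\vv(p,j+r)/\vv(p,j-r)\big)$ over the integers $j\in[r+1,J]$ is $O(\log J)$. So the balls $B(p,j)$ form a F\o lner sequence when $j$ runs through a suitable set of integers of density one.

Fix a F\o lner sequence. For a function $f$ on $\Fr(S)$, let $\Av_kf$ be its average over the frames based in $E_k$. Functions on $S$ and on its unit tangent bundle are regarded as functions on $\Fr(S)$. A bounded function $f\ge0$ has \emph{mean zero} if $\Av_kf\to0$. Since $\phi_t$ preserves the measure and moves base points by at most $|t|$,
\begin{equation}\label{eq:almostinv}
\big|\Av_k(f\circ\phi_t)-\Av_kf\big|\le\tau_k(|t|)\,\sup|f| .
\end{equation}

Suppose that a marking of $S$ is chosen for each $k$. Then $\Av_k$ defines a probability $P_k$ on $\Omega$. We call any weak limit of a subsequence of $(P_k)$ a \emph{limit measure}. By \eqref{eq:almostinv}, limit measures are invariant. A continuous function $f\ge0$ on $\Omega$ satisfies $\int f\,\de P_k\to0$ if and only if it vanishes on the support of every limit measure.

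\subsection{Calibrating functions}

For a frame $e$, with $F$-geodesic $x(t)$, set
\[
\ell_T(e)=\int_0^TF(\dot x)\,\de t,\qquad
\delta_T(e)=\ell_T(e)-d_F\big(x(0),x(T)\big)\ge0 .
\]
Thus $\delta_T$ measures the failure of the segment to minimize. It defines a continuous function on $\Omega$.

\begin{proposition}\label{prop:calib}
If $\delta_T$ has mean zero for every $T>0$, then $\K$ has mean zero.
\end{proposition}

\begin{proof}
We construct markings whose limit measures satisfy the hypothesis of Proposition~\ref{prop:abstract}. The index set will be a disjoint union of finite sets $\I_j$, $j\ge2$. In Steps 1--3 we fix $j$ and put
\[
\varepsilon=1/j,\qquad A=3+2/\lambda,\qquad\Lambda=(A+1)/\varepsilon,\qquad H=\Lambda^{3Q/\varepsilon}.
\]

\emph{Step 1: choice of a scale.} Given $R>0$, call $y\in S$ \emph{good} if
\[
\vv\big(y,(A+1)R\big)\le H\,\vv(y,\varepsilon R).
\]
By (G), for every large integer $s_0$ and every $y$,
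\[
\sum_{s=s_0}^{2s_0-1}\log\frac{\vv(y,\Lambda^{s+1})}{\vv(y,\Lambda^s)}\le3s_0Q\log\Lambda .
\]
So for each $k$ one of the summands, which are nonnegative, has average at most $3Q\log\Lambda$ over $E_k$. Let $R=\Lambda^s/\varepsilon$ for that value of $s$. By Markov's inequality, the points that are not good occupy a fraction at most $\varepsilon$ of $E_k$. Letting $s_0$ tend to infinity slowly enough with $k$, we obtain scales $R=R_k$ with this property and with
\begin{equation}\label{eq:slow}
R_k\to\infty,\qquad\tau_k(R_k)\to0,\qquad\Av_k\delta_{R_k}\to0 .
\end{equation}
We may discard the finitely many $k$ for which $s_0$ is not yet large, by taking the functions $u_i$, $i\in\I_j$, to be zero for them.

\emph{Step 2: a colored net.} Let $Z$ be a maximal set of good points with mutual distances greater than $2\varepsilon R$. If $z,z'\in Z$ and $\dist(z,z')\le AR$, then
\[
\vv(z',\varepsilon R)\ge\frac{\vv(z',(A+1)R)}H\ge\frac{\vv(z,\varepsilon R)}H\ge\frac{\vv(z,(A+1)R)}{H^2}.
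\]
The balls $B(z',\varepsilon R)$ are disjoint and contained in $B(z,(A+1)R)$. So at most $H^2$ points of $Z$, including $z$, lie within distance $AR$ of $z$. By greedy coloring, $Z$ is a union of sets $Z_i$, $i\in\I_j$, where $\I_j$ has $\lceil H^2\rceil$ elements and distinct points of the same $Z_i$ are more than $AR$ apart. The size of $\I_j$ does not depend on $k$. Put
\[
\hat u_i(x)=-\inf_{z\in Z_i}d_F(x,z),
\]
or $\hat u_i=0$ if $Z_i$ is empty. Then $\hat u_i(y)-\hat u_i(x)\le d_F(x,y)$ for all $x,y$.

Let $x(t)$ be an $F$-geodesic such that $y=x(R)$ is good. Choose $i$ and $z\in Z_i$ with $\dist(y,z)\le2\varepsilon R$. Then
\[
\hat u_i(y)\ge-4\varepsilon R,\qquad d_F(x(0),z)\ge\ell_R-\delta_R-4\varepsilon R .
\]
Every other $z'\in Z_i$ satisfies $d_F(x(0),z')\ge\lambda(A-3)R=2R\ge\ell_R$. Consequently
\begin{equation}\label{eq:gain}
\hat u_i(x(R))-\hat u_i(x(0))\ge\ell_R-\delta_R-8\varepsilon R .
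\end{equation}

By Lemma~\ref{lem:smooth} there are smooth functions $\tilde u_i$ with $|\tilde u_i-\hat u_i|\le1$ and $|\de\tilde u_i-\alpha|\le1+\varepsilon\lambda$, whose derivatives are bounded independently of $k$. Set $u_i=(1-\varepsilon)\tilde u_i$. Then
\[
|\de u_i-\alpha|\le(1-\varepsilon)(1+\varepsilon\lambda)+\varepsilon(1-\lambda)\le1 ,
\]
so \eqref{eq:marking} holds with constants independent of $k$. Replacing $\hat u_i$ by $u_i$ lowers the left side of \eqref{eq:gain} by at most $2\varepsilon R+2$.

\emph{Step 3: from the scale $R$ to a fixed scale.} Define
\[
G_T=\min_{i\in\I_j}\int_0^T(1-\eta_i\circ\phi_t)\,\de t
=\min_{i\in\I_j}\Big[\ell_T-u_i(x(T))+u_i(x(0))\Big].
\]
We have $0\le G_T\le2T$. By Step 2, $G_R\le\delta_R+10\varepsilon R+2$ whenever $x(R)$ is good. By Step 1, \eqref{eq:almostinv} and \eqref{eq:slow}, the point $x(R_k)$ is good for all but a fraction $\varepsilon+o(1)$ of the frames over $E_k$. Hence
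\[
\limsup_{k\to\infty}\Av_kG_{R_k}/R_k\le12\varepsilon .
\]
The integrands $1-\eta_i$ are nonnegative. So for fixed $T$,
\[
G_R\ge\sum_{0\le m<\lfloor R/T\rfloor}G_T\circ\phi_{mT}.
\]
Using \eqref{eq:almostinv} and \eqref{eq:slow} again, we conclude that
\begin{equation}\label{eq:fixedscale}
\limsup_{k\to\infty}\Av_kG_T/T\le12/j\qquad\text{for every }T>0 .
\end{equation}

\emph{Step 4: the limit.} Carry out the construction for every $j$. This gives a marking for each $k$. Let $P$ be a limit measure. The functions $G_T$ are continuous on $\Omega$, so \eqref{eq:fixedscale} gives $\int G_T\,\de P\le12T/j$. Divide by $T$ and let $T\to\infty$. By Birkhoff's theorem,
\[
\int\Big(1-\max_{i\in\I_j}f_i\Big)\,\de P\le\frac{12}j\qquad\text{for every }j .
\]
Hence $\sup_if_i=1$ almost everywhere, and Proposition~\ref{prop:abstract} gives $\int\K\,\de P=0$. This holds for every limit measure, so $\K$ has mean zero.
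\end{proof}

\subsection{The mean index}

We recall the Cartan--Hadamard argument in the form that we need.

\begin{lemma}\label{lem:CH}
Let $(N,h,\alpha)$ be a simply connected bounded triple whose Randers metric has no conjugate points. Then every $F$-geodesic minimizes, and \emph{(U)} holds.
\end{lemma}

\begin{proof}
The exponential map of $F$ at $x$ is a $C^1$ local diffeomorphism. By the Gauss lemma and the fundamental inequality \cite{BCS}, along a lift to $T_xN$ of a curve in $N$ the function $F(x,\cdot)$ increases at most by the $F$-length of the curve. So lifts stay in compact sets and can always be continued. The exponential map is therefore a covering, hence a diffeomorphism. The same inequality now shows that geodesics from $x$ minimize. The forward $F$-ball of radius $2r$ about $x$ is then contractible, and it lies between $B(x,r)$ and $B(x,2r/\lambda)$.
\end{proof}

Let $\nu(e,T)$ be the index of the second variation of $F$-length, with fixed endpoints, along the geodesic of $e$ restricted to $[0,T]$. It vanishes for all $e$ and $T$ exactly when $F$ has no conjugate points. On fields orthogonal to the geodesic, the second variation is essentially positive and depends continuously on $\omega\in\Omega$. So its index $\nu(\cdot,T)$ is lower semicontinuous on $\Omega$, while the sum $\nu^+(\cdot,T)$ of index and nullity is upper semicontinuous, hence bounded (see \cite[Section~2]{JMP}). Put
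\[
\bar\nu=\liminf_{T\to\infty}\frac1T\limsup_{k\to\infty}\Av_k\nu(\cdot,T).
\]

\begin{theorem}\label{thm:randers}
Let $(S,h,\alpha)$ be a bounded triple satisfying \emph{(G)} and \emph{(U)}, and fix a F\o lner sequence. Then $\bar\nu=0$ if and only if $|R^h|+|\de\alpha|$ has mean zero.
\end{theorem}

\begin{proof}
We use the space $\Omega$ with no marking. Let $P$ be any limit measure.

Assume that $\bar\nu=0$, and consider the open set $O_T=\{\nu(\cdot,T)\ge1\}$. Fields supported in disjoint intervals are orthogonal for the second variation. So for $L>T$,
\[
\nu(\cdot,L)\ge\sum_{0\le m<\lfloor L/T\rfloor}\mathbf 1_{O_T}\circ\phi_{mT}.
\]
By invariance and lower semicontinuity,
\[
\lfloor L/T\rfloor\,P(O_T)\le\int\nu(\cdot,L)\,\de P\le\limsup_{k\to\infty}\Av_k\nu(\cdot,L).
\]
Hence $P(O_T)=0$, and the support of $P$ misses every $O_T$. Let $\omega$ be in the support. By Lemma~\ref{lem:local}(a), its Randers metric has no conjugate points at all, and by (U) its manifold is simply connected. Lemma~\ref{lem:CH} gives $\delta_T(\omega)=0$. Thus $\delta_T$ has mean zero for every $T$, and Proposition~\ref{prop:calib} applies.

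Conversely, assume that $\K$ has mean zero. By Lemma~\ref{lem:local}(a), for $\omega$ in the support of $P$ the metric is flat and $\alpha$ is closed. So $\nu^+(\omega,T)=0$. Upper semicontinuity gives $\Av_k\nu(\cdot,T)\to0$ for every $T$.
\end{proof}

\begin{corollary}\label{cor:riem}
Let $(S,h)$ be a complete simply connected Riemannian $n$-manifold of bounded geometry, without conjugate points, such that $\vol\,B(x,r)\le Cr^Q$ for all $x\in S$ and $r\ge1$, with $Q<n+1$. Then
\[
\frac1{\vol(E_k)}\int_{E_k}|R^h|\longrightarrow0
\]
for every F\o lner sequence. Moreover, for all $r,\varepsilon>0$ there is a ball of radius $r$ on which $|R^h|<\varepsilon$.
\end{corollary}

\begin{proof}
Take $\alpha=0$. Lemma~\ref{lem:CH} gives (U), and Theorem~\ref{thm:randers} gives the first claim. A point in the support of a limit measure is then a flat manifold, and it is a pointed limit of copies of $S$. This gives the second claim.
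\end{proof}

\section{The rigidity theorem in stationary spacetimes}\label{sec:stationary}

\subsection{Stationary metrics and their Randers metrics}

A standard stationary metric has the form $g=g_0+2\vartheta\,\de t-\beta\,\de t^2$, where $g_0$ is a Riemannian metric and $\vartheta$ is a one-form on $S$. It takes the form \eqref{eq:metric} with $\alpha=\vartheta/\beta$ and $h=g_0/\beta+\alpha^2$, and then $|\alpha|_h<1$. We say that $(M,g)$ has \emph{bounded geometry} if $(S,h,\alpha)$ is a bounded triple and $\log\beta$ is bounded together with each of its covariant derivatives. Tensors on $M$ are measured with the Riemannian metric $\beta\,[h+(\de t-\alpha)^2]$.

Call $\kappa\in\R$ \emph{regular} if $\inf\big(1+\kappa\beta-|\alpha|_h^2\big)>0$. The regular values form an open half-line that contains $[0,\infty[$. For regular $\kappa$, put
\[
h_\kappa=(1+\kappa\beta)\,h,\qquad F_\kappa(v)=|v|_{h_\kappa}+\alpha(v).
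\]
Then $(S,h_\kappa,\alpha)$ is a bounded triple. Since $h_\kappa$ and $h$ are uniformly equivalent, they have the same F\o lner sequences and the same functions of mean zero, and each of (G) and (U) holds for both or for neither. The metric $F_0$ is the Fermat metric of \cite{CJM}.

For a curve $\gamma(s)=(t(s),x(s))$ with $\dot x\ne0$, define
\[
\Psi=-g(\dot\gamma,\Y)=\beta\big(\dot t-\alpha(\dot x)\big),\qquad
\chi=\sqrt\beta\,|\dot x|_h-\psi,\qquad \psi=\sqrt{\kappa+1/\beta}.
\]
Direct expansion gives the two identities
\begin{align}
\tfrac12g(\dot\gamma,\dot\gamma)-\tfrac\kappa2&=\tfrac12\chi^2+\chi\psi+\frac{1-\Psi^2}{2\beta},\label{eq:first}\\
\tfrac12g(\dot\gamma,\dot\gamma)+\dot t+\tfrac\kappa2&=F_\kappa(\dot x)+\tfrac12\chi^2-\frac{(\Psi-1)^2}{2\beta}.\label{eq:second}
\end{align}
A \emph{$\kappa$-geodesic} is a geodesic with $\Psi=1$ and $g(\dot\gamma,\dot\gamma)=\kappa$; by \eqref{eq:first}, these conditions amount to $\Psi=1$ and $\chi=0$. By \eqref{eq:second}, a curve with $\Psi=1$ and $\chi=0$ is a geodesic if and only if $x$ is a reparameterized $F_\kappa$-geodesic. So the $\kappa$-geodesics, up to translation in $t$, correspond to the $F_\kappa$-geodesics.

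\subsection{Comparison of the indices}

Let $\gamma:[0,b]\to M$ be a $\kappa$-geodesic, and let $I$ be its index form on $H^1$ fields vanishing at the endpoints. As in \cite{GMPT,JMP}, let $\mathcal H_*$ be the space of those fields $V$ for which $g(V',\Y)-g(V,\Y')$ is constant. Let $\mathcal H_0\subset\mathcal H_*$ be the subspace, of codimension at most one, on which this constant is zero. The \emph{Morse index} $\mu$ of $\gamma$ is the index of $I$ on $\mathcal H_*$. By \cite{GMPT}, it is finite, and it equals the Maslov index if $b$ is not a conjugate instant. In particular, $\mu=0$ if there are no conjugate instants in $]0,b]$.

Let $\nu$ be the index of the second variation $J$ of $F_\kappa$-length along $x$. For light rays, the relation between $\mu$ and $\nu$ was established in \cite{CJM}. We need the following version for all $\kappa$.

\begin{lemma}\label{lem:index}
We have $|\mu-\nu|\le1$, and $\nu\le\mu$ if $\kappa\ge0$. Moreover, $\mu$ is a lower semicontinuous function of the geodesic.
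\end{lemma}

\begin{proof}
Write $V=(\tau,\xi)$, with $\tau$ the component along $\partial_t$. Let $p$ and $q$ be the first variations of $\chi$ and $\Psi$ in the direction $V$. Since $\Y$ is a Killing field, $q=-g(V',\Y)+g(V,\Y')$. The first variation of \eqref{eq:first} and the second variation of \eqref{eq:second} give
\begin{equation}\label{eq:variations}
\int_0^bp\,\psi\,\de s=\int_0^b\frac q\beta\,\de s,\qquad
I(V,V)=J(\xi,\xi)+\int_0^b\Big(p^2-\frac{q^2}\beta\Big)\de s .
\end{equation}
The function $p$ depends only on $\xi$, while $q$ is the sum of $\beta\dot\tau$ and terms that depend only on $\xi$. So for each $\xi$ there is exactly one $\tau$, vanishing at the endpoints, that makes $q$ constant. Thus $V\mapsto\xi$ identifies $\mathcal H_*$ with the space of all $H^1$ fields along $x$ vanishing at the endpoints. The form induced by $I$ on this space depends continuously on $\gamma$, which proves the semicontinuity.

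On $\mathcal H_0$ we have $I(V,V)\ge J(\xi,\xi)$. So the index of $I$ on $\mathcal H_0$ is at most $\nu$, and $\mu\le\nu+1$.

For the lower bounds, start from a $\nu$-dimensional space of fields $\xi$ on which $J$ is negative definite. If $f$ vanishes at the endpoints, then adding $f\dot x$ to $\xi$ leaves $J(\xi,\xi)$ unchanged and adds $\dot f\psi$ to $p$. Choosing $f$ linearly in $\xi$, we may assume that $p=p_0\psi$ with $p_0$ constant. Lift $\xi$ to $V\in\mathcal H_*$, and put $m=\int_0^b\beta^{-1}\de s$. Then $\int_0^b\psi^2\,\de s=m+\kappa b>0$. The first identity in \eqref{eq:variations} gives $p_0(m+\kappa b)=qm$, and the second becomes
\[
I(V,V)=J(\xi,\xi)-\frac{\kappa\,b\,m}{m+\kappa b}\,q^2 .
\]
If $\kappa\ge0$, this form is negative definite, so $\mu\ge\nu$. In every case it is negative definite on the kernel of the linear functional $q$, so $\mu\ge\nu-1$.
\end{proof}

\subsection{The main theorem}

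Fix a F\o lner sequence in $S$. For an $h_\kappa$-unit vector $v$, consider the $\kappa$-geodesic whose projection starts in the direction $v$. Let $\mu_\kappa(v,T)$ be the Morse index of the initial segment whose projection has $h_\kappa$-length $T$. The \emph{mean Morse index} is
\[
\bar\mu_\kappa=\liminf_{T\to\infty}\frac1T\limsup_{k\to\infty}\Av_k\mu_\kappa(\cdot,T),
\]
where the averages are those of the metric $h_\kappa$.

\begin{theorem}\label{thm:main}
Let $(M,g)$ be a stationary spacetime \eqref{eq:metric} of bounded geometry such that $(S,h)$ satisfies \emph{(G)} and \emph{(U)}.
\begin{itemize}
\item[(a)] For every regular $\kappa$, we have $\bar\mu_\kappa=0$ if and only if $|R^{h_\kappa}|+|\de\alpha|$ has mean zero.
\item[(b)] If $\bar\mu_\kappa=0$ for two different regular values of $\kappa$, then $|R^g|+|\nabla\Y|$ has mean zero.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:index}, $\bar\mu_\kappa$ equals the mean index $\bar\nu$ of $(S,h_\kappa,\alpha)$. So (a) follows from Theorem~\ref{thm:randers}.

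For (b), let $\kappa_1,\kappa_2$ be the two values. Form the space $\Omega$ for $(S,h_{\kappa_1},\alpha)$, carrying along the function $\beta$ (see Lemma~\ref{lem:compact}). Let $\omega$ be in the support of a limit measure. By (a) and Lemma~\ref{lem:local}(a), on its manifold $N$ the form $\alpha$ is closed and both $h_{\kappa_1}$ and $h_{\kappa_2}$ are flat. Since $N$ is simply connected, $(N,h_{\kappa_1})$ is Euclidean space.

The ratio $\rho=(1+\kappa_2\beta)/(1+\kappa_1\beta)$ lies between two positive constants, and $\rho\,h_{\kappa_1}$ has zero scalar curvature. So $\log\rho$ is harmonic if $n=2$, and $\rho^{(n-2)/4}$ is harmonic if $n\ge3$. By Liouville's theorem $\rho$ is constant, and hence so is $\beta$. The metric \eqref{eq:metric} on $\R\times N$ is therefore flat, and $\Y$ is parallel. Thus the continuous function $|R^g|+|\nabla\Y|$ on $\Omega$ vanishes on the support of every limit measure, and it has mean zero.
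\end{proof}

For $\kappa=0$, the condition in (a) implies that the curvature of the conformal metric $g/\beta$ has mean zero. This is what we call conformal flatness in the mean.

\begin{corollary}\label{cor:noconj}
Let $(M,g)$ be a simply connected stationary spacetime \eqref{eq:metric} of bounded geometry satisfying \emph{(G)}. The following hold along every F\o lner sequence.
\begin{itemize}
\item[(a)] If no lightlike geodesic has conjugate points, then $|R^h|+|\de\alpha|$ has mean zero.
\item[(b)] If no timelike geodesic has conjugate points, or if no spacelike geodesic has conjugate points, then $|R^g|+|\nabla\Y|$ has mean zero.
\end{itemize}
\end{corollary}

\begin{proof}
Every $0$-geodesic segment is a limit of $\kappa$-geodesic segments with $\kappa<0$, and also with $\kappa>0$. By the semicontinuity in Lemma~\ref{lem:index}, each of the hypotheses implies that $\mu=0$ on all $0$-geodesic segments. The same lemma then shows that $F_0$ has no conjugate points, and Lemma~\ref{lem:CH} gives (U). So Theorem~\ref{thm:main} applies. In case (a) we have $\bar\mu_0=0$. In case (b) we have $\bar\mu_\kappa=0$ for an interval of regular values.
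\end{proof}

\subsection{Almost periodic and random spacetimes}

Consider a metric
\begin{equation}\label{eq:coords}
g=g_0+2\vartheta\,\de t-\beta\,\de t^2\qquad\text{on }\R\times\R^n ,
\end{equation}
whose coefficients are bounded together with each of their partial derivatives, and where $g_0$ and $\beta$ are uniformly positive. It has bounded geometry and satisfies (U) and (G), with $Q=n$. We take the cubes $[-k,k]^n$ as the F\o lner sequence.

\begin{corollary}\label{cor:random}
Assume that the coefficients of \eqref{eq:coords} are almost periodic in the sense of Bohr. Then:
\begin{itemize}
\item[(a)] either $\bar\mu_0>0$, or $g/\beta$ is isometric to the Minkowski metric;
\item[(b)] either $\bar\mu_\kappa>0$ for all regular $\kappa$ with at most one exception, or $g$ is isometric to the Minkowski metric.
\end{itemize}
The same conclusions hold almost surely if the coefficients form a random field, with nonrandom bounds, whose law is invariant and ergodic under the translations of $\R^n$. In particular, an almost periodic or ergodic random Riemannian metric on $\R^n$, with these bounds and without conjugate points, is flat.
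\end{corollary}

\begin{proof}
Let $f$ be one of the functions $|R^h|+|\de\alpha|$ and $|R^g|+|\nabla\Y|$. In the almost periodic case the derivatives of the coefficients are almost periodic, because they are uniformly continuous. So $f$ is almost periodic and nonnegative, and it has mean zero only if it vanishes identically. In the random case, the ergodic theorem says that the Euclidean averages of $f$ over the cubes converge almost surely to the expectation of $f(0)$. If this expectation is zero, then $f\equiv0$ almost surely, by invariance and continuity.

If $R^h=0$ and $\de\alpha=0$, then $h$ is Euclidean in suitable coordinates and $\alpha=\de\varphi$ for some function $\varphi$. So $g/\beta=h-\de(t-\varphi)^2$ is the Minkowski metric. If $R^g=0$ and $\nabla\Y=0$, the same holds with $\beta$ constant. Now apply Theorem~\ref{thm:main}. The Riemannian statement is the case $\beta=1$, $\vartheta=0$.
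\end{proof}

\section{The distribution of conjugate points and the role of the hypotheses}\label{sec:distribution}

We collect some consequences of Theorem~\ref{thm:main}, and examples that limit possible extensions.

\begin{itemize}
\item[(a)] Along a causal geodesic, the Maslov index is the number of conjugate instants counted with multiplicity \cite{GMPT}. Along a geodesic of any causal character to which the index theorem of \cite{JMP} applies, $\mu$ differs by at most one from the number of interior pseudo conjugate instants. In this sense $\bar\mu_\kappa$ is the frequency of such instants.
\smallskip

\item[(b)] Suppose that $\bar\mu_\kappa>0$. The function $\mu_\kappa(\cdot,T)$ is bounded for fixed $T$. So, for large $T$, the $\kappa$-geodesic segments of length $T$ that contain a true conjugate instant have positive upper density. Conjugate points are then not confined to a negligible part of space.
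\smallskip

\item[(c)] Flatness in the mean cannot be improved to flatness. Take on $\R^2$ the metric $\de r^2+f(r)^2\de\theta^2$, with $f$ convex, $f(r)=r$ near $0$, and $f'=2$ for large $r$. It has nonpositive curvature, bounded geometry and quadratic growth. Its product with Minkowski space of dimension $n-1$ is a nonflat static spacetime without conjugate points that satisfies all our hypotheses.
\smallskip

\item[(d)] The exceptional value in Corollary~\ref{cor:random}(b) can occur. Fix $\kappa_0\ge0$, let $\beta$ be periodic and nonconstant, and take $\alpha=0$ and $h=(1+\kappa_0\beta)^{-1}|\de x|^2$. Then $h_{\kappa_0}$ is flat, so $\bar\mu_{\kappa_0}=0$. Since $\Y$ is not parallel, $\bar\mu_\kappa>0$ for every other regular $\kappa$.
\smallskip

\item[(e)] The Killing field cannot be allowed to be lightlike. Consider the plane wave $2\,\de u\,\de v+a(u)^2|\de y|^2$ on $\R^{n+1}$, with $a$ positive, periodic and nonconstant. Its curvature is periodic and nonzero. Along a geodesic, $\dot u$ and $a^2\dot y$ are constant, and $\ddot v=aa'|\dot y|^2$. So the exponential map is triangular in the variables $(u,y,v)$, with invertible diagonal blocks, and there are no conjugate points.
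\smallskip

\item[(f)] Simple connectivity is needed: an infinite cyclic covering of a closed hyperbolic manifold has linear growth and no conjugate points. Some growth condition is needed as well, since hyperbolic space violates the last claim of Corollary~\ref{cor:riem}. The inequality $Q<n+1$ is used only in Lemma~\ref{lem:dim}; elsewhere any polynomial bound suffices. We leave open whether Theorem~\ref{thm:main} holds for every $Q$.
\end{itemize}

\appendix

\section{Compactness and smoothing}

We prove here the two technical facts used above. Convergence $\omega_m\to\omega$ means that there are embeddings into $N_m$ of an exhausting sequence of open subsets of $N$, preserving base points, with the following property: the pulled back frames converge, and the pulled back metrics, forms $\alpha$ and differentials $\de u_i$ converge smoothly on compact sets.

\begin{lemma}\label{lem:compact}
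The space $\Omega$ is compact and metrizable. The same holds if the objects also carry a function that is bounded together with each of its derivatives.
\end{lemma}

\begin{proof}
Every sequence has a convergent subsequence, by the Cheeger--Gromov compactness theorem \cite{Pe}, the Arzel\`a--Ascoli theorem and a diagonal argument.

To obtain a metric, identify $T_xN$ with $\R^n$ by means of $e$, and let $\mathrm{Exp}:\R^n\to N$ be the Riemannian exponential map. Assign to $\omega$ the data
\[
\dist(\mathrm{Exp}\,\cdot\,,\mathrm{Exp}\,\cdot\,),\qquad \mathrm{Exp}^*\alpha,\qquad u_i\circ\mathrm{Exp}-u_i(x),
\]
together with the pullback of the additional function, if there is one. These data lie in a countable product of spaces of continuous functions, which is metrizable for locally uniform convergence. They converge when $\omega$ does.

They also determine $\omega$. If two objects have the same data, the first item gives a distance preserving bijection that commutes with $\mathrm{Exp}$. It is a smooth isometry by the Myers--Steenrod theorem, and it preserves the frame and the functions. It preserves $\alpha$ at the regular values of $\mathrm{Exp}$, which are dense, and hence everywhere. By sequential compactness, the metric induced by this injection has exactly the convergent sequences described above.
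\end{proof}

\begin{lemma}\label{lem:smooth}
Let $(S,h,\alpha)$ be a bounded triple, and let $\sigma>0$. There are constants $C_m$ with the following property. If $u(y)-u(x)\le d_F(x,y)$ for all $x,y$, then there is a smooth function $\tilde u$ with
\[
|\tilde u-u|\le1,\qquad|\de\tilde u-\alpha|\le1+\sigma,\qquad|\nabla^m\tilde u|\le C_m\quad(m\ge1).
\]
\end{lemma}

\begin{proof}
The function $u$ is $2$-Lipschitz, and $|\de u-\alpha|\le1$ almost everywhere. Cover $S$ by normal charts of a fixed radius with bounded multiplicity. Choose a partition of unity $(\varphi_a)$, supported in the concentric charts of half that radius, with uniformly bounded derivatives. Let $u^a$ be the convolution of $u$, in the chart $a$, with a nonnegative mollifier at a small scale $r$.

The coefficients of $h$ and $\alpha$ are uniformly Lipschitz in these charts. So, uniformly on the support of $\varphi_a$, we have $|u^a-u|=O(r)$ and $|\de u^a-\alpha|\le1+O(r)$. The derivatives of $u^a$ are bounded in terms of $r$. The function $\tilde u=\sum_a\varphi_au^a$ satisfies
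\[
\de\tilde u=\sum_a\varphi_a\,\de u^a+\sum_a(u^a-u)\,\de\varphi_a ,
\]
and it has the required properties when $r$ is small enough.
\end{proof}

\end{document}
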